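\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage,xspace,enumitem}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\ensuremath{\mathsf{OPT}}\xspace}
\newcommand{\CTP}{\textsf{CTP}\xspace}
\newcommand{\KTSP}{\textsf{$k$-TSP}\xspace}
\newcommand{\SReward}{\textsf{Stoch-Reward $k$-TSP}\xspace}
\newcommand{\SCost}{\textsf{Stoch-Cost $k$-TSP}\xspace}
\newcommand{\SEdge}{\textsf{Stoch-Edge $k$-TSP}\xspace}
\newcommand{\PSPACE}{\ensuremath{\mathsf{PSPACE}}\xspace}
\newcommand{\rate}{\mathsf{rate}}
\newcommand{\dfs}{\mathsf{dfs}}
\newcommand{\val}{\mathsf{val}}

\title{Inapproximability of the Canadian Traveler Problem\\ and of $k$-TSP with Stochastic Edges}
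\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the stochastic Canadian Traveler Problem (\CTP), the edges of an undirected graph have independent random lengths with known distributions. A traveler learns the length of an edge on reaching one of its endpoints, and must walk from $s$ to $t$ at minimum expected cost. When only the edges at $t$ are random, the stochastic \KTSP algorithms of Jiang, Li, Liu and Singla give an $O(1)$-approximation, and a fixed tour achieves it. The general problem, due to Papadimitriou and Yannakakis, is \PSPACE-hard to solve exactly, but its approximability has remained open.

We prove that \CTP is \PSPACE-hard to approximate within \emph{every} constant factor. It has no $2^{\log^{1-\epsilon} n}$-approximation unless \PSPACE has quasi-polynomial time algorithms, and no $n^{c/\log\log n}$-approximation, for some $c>0$, unless the Exponential Time Hypothesis fails. This holds even when all edges have unit length and each is present with probability $1/2$ or $1$. The same bounds follow for \KTSP with random edge lengths. Moreover, unless $\PSPACE=\mathsf{MA}$, constant-factor policies of polynomial size do not even exist. In directed graphs we prove \PSPACE-hardness for the factor $2^{n^{1-\epsilon}}$.

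The proof has three ingredients. We measure a search by its expected cost per unit of success probability, and show that this measure is hard to approximate within some constant. We amplify the gap by substituting an instance for its own edges. Finally, we build one-way streets out of undirected random edges.
\end{abstract}

\section{Introduction}

Imagine a salesperson who has to make a round of visits in winter. She has a road map and a forecast that gives, for each road, the chance that snow has closed it. She finds out whether a road is open only when she reaches one of its ends. How should she drive?

With a single destination, this is the \emph{Canadian Traveler Problem} (\CTP) of Papadimitriou and Yannakakis~\cite{PY91}, a standard model of navigation under uncertainty in operations research and artificial intelligence~\cite{PT96,NK08,EKH10}. If she must instead visit any $k$ cities, it is a stochastic version of \KTSP.

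An instance of the salesperson's problem has three kinds of data: the demand at each city, the time needed to serve it, and the travel times. Uncertainty in the first two is well understood. Answering a question of Ene, Nagarajan and Saket~\cite{ENS17}, Jiang, Li, Liu and Singla~\cite{JLLS20} gave $O(1)$-approximations for random demands (\SReward) and for random service costs (\SCost). Their policies are \emph{non-adaptive}: one list of cities, fixed in advance, competes with the best decision tree.

These results already cover a special case of \CTP. Join each city $v$ to a new vertex $t$ by an edge whose length is the random service cost of $v$. Then \SCost with $k=1$ is exactly \CTP with all random edges incident to $t$. For the case where these edges are either free or blocked, a constant factor was first obtained by van Ee and Sitters~\cite{ES18}.

It is natural to ask whether such guarantees survive when any edge may be random. Is there an efficient $O(1)$-approximation? If not, is there at least a concisely described policy that is $O(1)$-approximate? Little has been known about either question. Depth-first search with a doubling threshold on the edge lengths is an $O(n)$-approximation. Exact solution was shown to be $\#\mathsf{P}$-hard in~\cite{PY91}, and \PSPACE-hard by Fried, Shimony, Benbassat and Wenner~\cite{FSBW13}. The latter reduction has a very small gap, and its authors leave approximation open. We know of no earlier result that rules out even a $1.01$-approximation.

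We answer both questions in the negative, under standard complexity assumptions.

\subsection{\CTP and \SEdge}

\noindent\textbf{\CTP:} We are given an undirected graph on $n$ vertices, two of which are $s$ and $t$. Each edge has an independent length in $\mathbb{Q}_{\ge0}\cup\{\infty\}$, drawn once from an explicitly given distribution. A traveler starts at $s$ and sees the lengths of all edges incident to the vertices she visits. A \emph{policy} chooses her moves from what she has seen, and must reach $t$ with probability one. The goal is to minimize the expected length of the walk. We write \OPT for the minimum.

\smallskip
Call an instance \emph{simple} if it has only two kinds of edges. A \emph{sure} edge always has length $1$. A \emph{coin} edge has length $1$ (``present'') or $\infty$ (``missing''), each with probability $1/2$. Our instances contain an $s$--$t$ path of sure edges, so \OPT is finite.

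\begin{restatable}{theorem}{thmMain}\label{thm:main}
The following hold for \CTP, even on simple instances.
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=2pt]
\item For every constant $\alpha\ge1$, approximating \OPT within factor $\alpha$ is \PSPACE-hard.
\item For every $\epsilon\in(0,1)$, no polynomial-time algorithm approximates \OPT within $2^{\log^{1-\epsilon}n}$, unless every language in \PSPACE can be decided in quasi-polynomial time.
\item For some constant $c>0$, no polynomial-time algorithm approximates \OPT within $n^{c/\log\log n}$, unless the Exponential Time Hypothesis (ETH) fails.
\end{enumerate}
The same factors are unattainable by policies that compute each move in polynomial time, assuming $\PSPACE\ne\mathsf{BPP}$ in (a), and the randomized versions of the assumptions in (b) and (c).
\end{restatable}

In particular, there is no polylogarithmic approximation under the assumption in (b). We do not determine where the best ratio lies between $n^{c/\log\log n}$ and $O(n)$.

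\smallskip
\noindent\textbf{\SEdge:} The graph and the information model are as in \CTP. The traveler starts at a root and must visit $k$ distinct vertices, at minimum expected length.

\begin{restatable}{corollary}{corEdge}\label{cor:edge}
Parts (a)--(c) of Theorem~\ref{thm:main} also hold for \SEdge, and for \CTP on multigraphs whose edge lengths are identically distributed.
\end{restatable}

\subsection{Concise Policies and Directed Graphs}

A constant adaptivity gap, as in~\cite{JLLS20}, says that a good policy with a short description \emph{exists}, however hard it may be to find. A fixed tour makes little sense when edges can be missing. One could still hope for a fixed priority order, a table of indices, or some other compact rule. To cover all of these at once, say that a policy has \emph{size} $z$ if it is implemented by a Boolean circuit of size $z$. The circuit reads the current vertex, the edge states seen so far, its own memory and fresh random bits. It outputs the next move and the new memory.

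\begin{restatable}{theorem}{thmConcise}\label{thm:concise}
Suppose that for some constant $\alpha$, every simple instance of \CTP has an $\alpha$-approximate policy of size $n^{O(1)}$. Then $\PSPACE=\mathsf{MA}$, and in particular the polynomial hierarchy collapses.
\end{restatable}

In \emph{directed} \CTP the traveler moves along arcs and sees the arcs leaving the vertices she visits. Acyclic instances are solvable by dynamic programming~\cite{NK08}. In general, not even polynomial factors are achievable.

\begin{restatable}{theorem}{thmDirected}\label{thm:directed}
For every $\epsilon\in(0,1)$, approximating \OPT for directed \CTP within $2^{n^{1-\epsilon}}$ is \PSPACE-hard.
\end{restatable}

\subsection{High-level Techniques}

The difficulty with undirected graphs is that no decision is final. A traveler who regrets a choice can walk back, which costs no more than she has already paid. Placing hard instances in series does not enlarge a gap either, because their costs merely add.

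\smallskip
\noindent\textbf{Substitution.} Since \CTP asks to get from one vertex to another, a whole instance can play the role of an edge. Replacing the edges of an instance by copies of itself should square the gap. This is the self-improvement idea that Karger, Motwani and Ramkumar~\cite{KMR97} used for the longest path problem. It does not apply to the problems of~\cite{JLLS20}, since after one substitution the random edges are no longer incident to $t$.

Expected cost, however, need not multiply under substitution. A copy is more flexible than an edge: the traveler can explore part of it and leave if it looks bad. We therefore prove lower bounds on the \emph{rate}, the least expected cost per unit of success probability over all searches that may give up. Rates are supermultiplicative. For upper bounds we use depth-first searches that never give up. Their costs are submultiplicative, and a traveler can follow them on foot.

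\smallskip
\noindent\textbf{The initial gap.} We start from stochastic satisfiability~\cite{Pap85,CFLS97}. The traveler sets the variables one at a time by choosing routes. Each satisfied clause gives her a ``ticket'', which leads to $t$ with small probability. Nothing prevents her from returning to take the second route of a variable. We set the prices so that this yields fewer tickets per unit cost than starting a fresh copy of the formula.

\smallskip
\noindent\textbf{Valves.} The preceding steps need one-way streets. For example, a clause must not serve as a passage between its literals. We make these from undirected edges by hiding information. Join two vertices by many paths, few of which are open, and put all the random edges near one end. From that end an open path is cheap to find. From the other end every attempt requires a long walk.

\subsection{Further Related Work}

Nikolova and Karger~\cite{NK08} solve \CTP exactly on some special graphs, and van Ee and Sitters~\cite{ES18} prove it $\mathsf{NP}$-hard on series-parallel graphs. Sampling-based heuristics are studied in~\cite{EKH10}. A separate literature treats adversarial blockages and compares with the shortest path in hindsight~\cite{PY91,BS91,Wes08}. Its lower bounds on competitive ratios do not apply here, since our benchmark has the same information as the algorithm.

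Condon, Feigenbaum, Lund and Shor~\cite{CFLS97} proved the \PSPACE-hardness of approximating several games against nature. These include dynamic graph reliability, where arcs fail during the trip with probabilities that depend on the traveler's position. In \CTP the lengths are static and independent of her moves. Papadimitriou, Pollner, Saberi and Wajc~\cite{PPSW21} used~\cite{CFLS97} to show that online stochastic matching is \PSPACE-hard to approximate within some constant. Encoding quantified variables as a chain of forks is standard, and is also done in~\cite{FSBW13}. Our rate is modeled on the reservation values of Weitzman~\cite{Wei79} and the grades of Dumitriu, Tetali and Winkler~\cite{DTW03}.

\paragraph{Organization}
Section~\ref{sec:prelim} states the one external theorem that we use. Section~\ref{sec:approach} develops substitution and valves. Section~\ref{sec:undirected} builds the initial gap and proves Theorems~\ref{thm:main} and~\ref{thm:concise}. Section~\ref{sec:directed} proves Theorem~\ref{thm:directed}, and Appendix~\ref{app:cor} proves Corollary~\ref{cor:edge}.

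\section{Preliminaries}\label{sec:prelim}

\subsection{Policies and Approximation}

Policies may use private randomness. A \emph{partial} policy is also allowed to stop before reaching $t$. A policy is $\alpha$-approximate if its expected length is at most $\alpha\cdot\OPT$. An algorithm approximates \OPT within $\alpha$ if it outputs a number in $[\OPT,\alpha\cdot\OPT]$. ETH~\cite{IP01} implies that 3-SAT on $m$ variables cannot be decided in time $2^{o(m)}$. Logarithms are to base $2$.

\subsection{Stochastic Satisfiability}

A \emph{stochastic formula} $\Phi$ has variables $x_1,\dots,x_\nu$ and $M$ clauses of three literals each, with repetitions allowed. The indices are partitioned into a set $I_\exists$ of \emph{existential} variables and a set $I_R$ of \emph{random} variables. The variables are set in order. A random variable is a fair coin. An existential variable is chosen by a \emph{strategy}, as a function of the earlier values. Let $\val(\Phi)$ be the maximum, over all strategies, of the expected fraction of satisfied clauses. Deleting unused variables does not change this value, so we assume that every variable occurs.

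\begin{theorem}[Condon, Feigenbaum, Lund and Shor~\cite{CFLS97}]\label{thm:cfls}
There is a rational constant $\gamma\in(0,1)$ such that distinguishing $\val(\Phi)=1$ from $\val(\Phi)\le1-\gamma$ is \PSPACE-hard under polynomial-time many-one reductions.
\end{theorem}

This is the gap form of their hardness result for MAX SSAT. They show that every language in \PSPACE has a debate against a random player that can be verified, with one-sided error, using logarithmically many random bits and $O(1)$ queries. Writing each of the verifier's tests as a 3-CNF, with auxiliary existential variables placed last, gives $\Phi$.

\section{Our Approach via Substitution and Valves}\label{sec:approach}

\subsection{Search Networks and Substitution}

We first work in an auxiliary model, in which arcs are directed and returning to a known vertex is free.

A \emph{network} $N$ is an acyclic directed graph with a source $s$ that has no entering arcs and a sink $t$ that has no leaving arcs. We write $|N|$ for its number of arcs. There are three kinds of arcs:
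\begin{itemize}[itemsep=0pt,topsep=2pt]
\item a \emph{paid} arc is always present and costs $1$;
\item a \emph{free} arc is always present and costs $0$;
\item a \emph{coin} arc costs $0$ and is present with probability $1/2$, independently of all others.
\end{itemize}
A \emph{search} maintains a set of reached vertices, initially $\{s\}$, and knows the states of the arcs whose tails are reached. In each step it \emph{takes} a present arc from a reached vertex to an unreached one, and pays its cost. It may use private randomness and may stop at any time. It \emph{succeeds}, and stops, when it reaches $t$.

The arcs taken form a tree rooted at $s$. The search is \emph{depth-first} if each new arc starts on the tree path from $s$ to the most recently reached vertex. We use two measures of a network:
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item $\rate(N)$ is the largest $\rho$ such that every search satisfies $\E[\text{cost}]\ge\rho\cdot\p[\text{success}]$;
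\item $\dfs(N)$ is the least expected cost of a depth-first search that always succeeds.
\end{itemize}

Suppose that a network contains a copy of another network $N'$. The copy is \emph{isolated} if its vertices, other than its source and sink, are incident only to arcs of the copy. A search \emph{crosses} the copy if it takes an arc of the copy into the copy's sink.

\begin{lemma}\label{lem:copy}
For every search of a network that contains an isolated copy of $N'$,
\[
\E[\text{cost paid on the copy}]~\ge~\rate(N')\cdot\p[\text{the copy is crossed}].
\]
\end{lemma}

\begin{proof}
We define a search of $N'$. It samples all coins outside the copy privately, simulates the given search, and takes an arc of the copy whenever the given search does. An inner vertex of the copy can only be reached by an arc of the copy. Hence each such step is legal in $N'$, and every coin of the copy that the simulation needs is known at that time. The new search succeeds exactly when the copy is crossed, and it pays at most what the given search pays on the copy. Now apply the definition of $\rate(N')$.
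\end{proof}

The \emph{product} $N\circ N'$ is obtained by replacing every paid arc $(u,v)$ of $N$ by its own isolated copy of $N'$, with source $u$, sink $v$ and fresh coins. Clearly $|N\circ N'|\le|N|\cdot|N'|$.

\begin{lemma}[Substitution]\label{lem:product}
For all networks $N$ and $N'$ with finite $\dfs(N)$ and $\dfs(N')$,
\[
\rate(N\circ N')\ge\rate(N)\cdot\rate(N')\qquad\text{and}\qquad \dfs(N\circ N')\le\dfs(N)\cdot\dfs(N').
\]
\end{lemma}

\begin{proof}
Take any search of $N\circ N'$, and let $Y$ be the number of copies it crosses. Summing Lemma~\ref{lem:copy} over the copies gives $\E[\text{cost}]\ge\rate(N')\cdot\E[Y]$.

Now simulate this search on $N$, sampling the coins inside the copies privately.Take a free or coin arc of $N$ when the given search does, and take a paid arc when its copy is crossed. A copy can only be entered at its source, so these steps are legal, and the two searches always have the same reached vertices of $N$. The new search has cost $Y$ and the same success event. Thus $\E[Y]\ge\rate(N)\cdot\p[\text{success}]$, which proves the first inequality.

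For the second, follow an optimal depth-first search of $N$. Whenever it takes a paid arc, run an optimal depth-first search of $N'$ in the corresponding copy. That run always reaches the head of the arc. The decision to enter a copy is independent of the copy's coins, so the expected cost is $\dfs(N)\cdot\dfs(N')$.

It remains to check that the combined search is depth-first. After each outer step, its tree path to the latest vertex passes through the same vertices of $N$ as the outer tree path. During an inner run started at $u$, its tree path consists of the path to $u$ followed by the inner tree path. In both cases the next arc starts on this path.
\end{proof}

\subsection{Valves: From Networks to Undirected Graphs}

Let $N$ be a network with $S=|N|\ge256$ arcs and no isolated vertices. Put
\[
j=\lceil4\log S\rceil,\qquad R=2^j,\qquad L=RS^3.
\]
Then $6j\le S$ and $R^2\ge RS^4=LS$.

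We define a simple instance $G(N)$ of \CTP. It contains the vertices of $N$. For each arc $e=(u,v)$ we add a new vertex $w_e$ and two gadgets.
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item A \emph{gate} joins $u$ to $w_e$. It is a path of $L$ sure edges if $e$ is paid, one sure edge if $e$ is free, and one coin edge if $e$ is a coin arc. In the last case we identify the states of the edge and the arc.
\item A \emph{valve} joins $w_e$ to $v$. It consists of $RS$ internally disjoint paths, called \emph{strands}. Starting from $w_e$, a strand has $j$ coin edges followed by $R$ sure edges. The vertex between these two parts is its \emph{joint}.
\end{itemize}
A strand is \emph{open} if all its edges are present, which has probability $1/R$. Finally, we add an \emph{escape path} of $LS$ sure edges from $s$ to $t$. The graph has $S^{O(1)}$ vertices.

\begin{lemma}[Valves]\label{lem:valve}
In $G(N)$ we have $\OPT\le2L\cdot\dfs(N)+2L$. On the other hand, every partial policy satisfies
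\[
\E[\text{length}]~\ge~L\cdot\min\{\rate(N),S\}\cdot\p[\text{$t$ is reached}].
\]
\end{lemma}

\noindent\textbf{Intuition.} About $R$ strands must be tried to find an open one. A try costs at most $2j$ from $w_e$, but at least $R$ from $v$. We chose $L$ so that passing all valves forwards is cheaper than one paid arc, while passing one valve backwards is as expensive as all paid arcs together.

\begin{proof}
\textbf{Upper bound.} The traveler imitates an optimal depth-first search. At a vertex $u$ of $N$ she sees the first edge of each gate leaving $u$, so she has the information that the search needs. To take an arc $e=(u,v)$, she first retraces the tree path back to $u$, using the open strands she has already found. She crosses the gate of $e$ and tries its strands one by one, returning to $w_e$ whenever she meets a missing edge. She follows the first open strand to $v$. If no strand is open, she retraces the tree path to $s$ and takes the escape path.

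The search is depth-first, so each arc is used at most once forwards and once backwards. The gate of a paid arc thus contributes at most $2L$ if the search takes that arc, and nothing otherwise. All other steps spent on one arc number at most
\[
2j\cdot RS+2(j+R)+2~\le~6jRS~\le~RS^2,
\]
which sums to at most $L$ over the $S$ arcs. A valve has no open strand with probability $(1-1/R)^{RS}\le e^{-S}$. So the escape path contributes at most $Se^{-S}\cdot LS\le L$ in expectation.

\smallskip
\noindent\textbf{Lower bound.} Stop the given partial policy as soon as one of the following events occurs:
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item[$\mathcal{E}_1$:] it arrives at $t$ along the escape path;
\item[$\mathcal{E}_2$:] it visits some $w_e$ for the first time, and arrives there along a strand;
\item[$\mathcal{E}_3$:] it arrives at $t$ along a strand.
\end{itemize}
If the original walk reaches $t$, then one of these events occurs. Let $\ell_1,\ell_2,\ell_3$ count the steps of the stopped walk on the escape path, in valves, and in gates, respectively. We charge $\mathcal{E}_i$ to $\ell_i$.

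\smallskip
\noindent\textbf{Event $\mathcal{E}_1$ (escape).} This requires walking the whole escape path, so $\E[\ell_1]\ge LS\cdot\p[\mathcal{E}_1]$.

\smallskip
\noindent\textbf{Event $\mathcal{E}_2$ (a valve is passed backwards).} Call a strand of $e$ \emph{tested} if its joint is visited at a time when $w_e$ has not been visited. Let $Q$ be the number of tested strands. Testing a strand requires walking its $R$ sure edges, so $\ell_2\ge RQ$.

No coin edge of a strand is seen until either its joint or $w_e$ is visited. Hence the event that a strand is tested is independent of the event that it is open. Since $\mathcal{E}_2$ requires a strand that is both tested and open, $\p[\mathcal{E}_2]\le\E[Q]/R$. Therefore
\[
\E[\ell_2]~\ge~R^2\cdot\p[\mathcal{E}_2]~\ge~LS\cdot\p[\mathcal{E}_2].
\]

\noindent\textbf{Event $\mathcal{E}_3$ (all arcs are respected).} As long as $\mathcal{E}_2$ has not occurred, every visited $w_e$ was first reached by crossing the whole gate of $e$ from the tail of $e$. In particular, no gate is entered or observed before its tail has been visited.

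Consider the first visit to a vertex $v\ne s$ of $N$, other than along the escape path. By the previous paragraph, the traveler does not arrive from the gate of an arc leaving $v$. So she arrives along a strand of some arc $e=(u,v)$, and she entered that strand at $w_e$. It follows that she has visited $u$, that $e$ is present, and that she has crossed the gate of $e$.

We can now define a search of $N$. It samples the valve coins privately, simulates the traveler, and takes the arc $e$ at each such first visit. Its steps are legal, and it knows every gate coin that the traveler sees. Its cost is at most $\ell_3/L$, and it succeeds on $\mathcal{E}_3$. Hence $\E[\ell_3]\ge L\cdot\rate(N)\cdot\p[\mathcal{E}_3]$.

\smallskip
Adding the three bounds proves the lemma.
\end{proof}

\section{Undirected \CTP}\label{sec:undirected}

We now supply the initial gap and derive the main theorem.

\thmMain*

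\subsection{The Construction}

Fix a stochastic formula $\Phi$ with $M$ clauses, and let $\gamma$ be as in Theorem~\ref{thm:cfls}. Let $d_i$ be twice the number of occurrences of $x_i$, so that $\sum_id_i=6M$. Define the \emph{entry fee} $f$ by
\begin{equation}\label{eq:fee}
f+\sum_{i\in I_\exists}d_i+\frac12\sum_{i\in I_R}d_i~=~12M.
\end{equation}
This is an integer, and $f\ge6M$. Choose an integer $a$ so that $p=2^{-a}$ satisfies
\[
\gamma/200~<~13Mp~\le~\gamma/100.
\]

The \emph{trial network} $T$ has a source $s$, a sink $t$, vertices $v_0,\dots,v_\nu$, one vertex for each literal $x_i$ and $\bar x_i$, and one vertex for each clause. They are joined as follows, with new inner vertices for every path.
\begin{enumerate}[itemsep=0pt,topsep=2pt]
\item A path of $f$ paid arcs leads from $s$ to $v_0$.
\item A \emph{route} for variable $i$ is a path of $d_i$ paid arcs starting at $v_{i-1}$. For $i\in I_\exists$ there is a route to $x_i$ and a route to $\bar x_i$. For $i\in I_R$ there is a route to $\bar x_i$ and a coin arc from $v_{i-1}$ to $x_i$.
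\item Each of the literals $x_i,\bar x_i$ has a free arc to $v_i$, and a free arc to every clause that contains it.
\item A \emph{ticket} is a path of $a$ coin arcs ending at $t$. One ticket starts at each clause, and $12M$ tickets start at $v_\nu$.
\end{enumerate}
A ticket \emph{wins} if all its arcs are present, which has probability $p$. We regard a random variable as true exactly when its coin arc is present.

The network $N_1$ consists of $K$ copies of $T$ and one path of $1/p$ paid arcs, all in parallel between a common source and a common sink. Here $K$ is a constant with $(1-\gamma/400)^K\le\gamma/100$. We have $|N_1|=M^{O(1)}$. Finally, put
\[
A=\frac{12}{13p}\Big(1+\frac{\gamma}{40}\Big),\qquad g=1+\frac{\gamma}{20},\qquad \lambda=\frac{13-\gamma}{12}\in[1,2].
\]
Since $(1+\gamma/40)(1+\gamma/20)\le1+\gamma/13\le13/(13-\gamma)$, these numbers satisfy
\begin{equation}\label{eq:params}
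1~\le~A~\le~gA~\le~\frac1{\lambda p}~\le~\frac1p.
\end{equation}

\subsection{The Initial Gap}

\begin{lemma}[Completeness]\label{lem:yes}
If $\val(\Phi)=1$, then $\dfs(N_1)\le A$.
\end{lemma}

\begin{proof}
We first describe a depth-first search of $T$. Pay the entry fee and follow a strategy that always satisfies $\Phi$. From $v_{i-1}$, go to the true literal of variable $i$. Visit each unreached clause of that literal in turn, following the clause's ticket as far as possible, and then move on to $v_i$. At $v_\nu$, try the remaining tickets.

A random variable costs $d_i$ only when it is false. By~\eqref{eq:fee}, the expected cost is therefore at most $12M$. Unless it succeeds earlier, the search tries all $13M$ tickets. So it succeeds with probability
\[
q~=~1-(1-p)^{13M}~\ge~13Mp\,(1-13Mp)~\ge~13Mp\,(1-\gamma/100)~\ge~\gamma/400.
\]

In $N_1$, run this search in the $K$ copies one after another, and use the paid path if all of them fail. This search is depth-first and always succeeds. Its expected cost is at most
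\[
\frac{12M}{q}+\frac{(1-q)^K}{p}~\le~\frac{12}{13p}\Big(1+\frac{\gamma}{99}\Big)+\frac{\gamma}{100p}~\le~A.\qedhere
\]
\end{proof}

\begin{lemma}[Soundness]\label{lem:no}
If $\val(\Phi)\le1-\gamma$, then $\rate(N_1)\ge gA$.
\end{lemma}

\noindent\textbf{Intuition.} An honest trial now collects at most $\lambda$ tickets per unit cost. A search can deviate by quitting a trial early, or by reaching both literals of a variable. Quitting does not help, because the entry fee is already paid and the tickets at $v_\nu$ are worth the remaining cost. A second literal does not help, because it yields at most one ticket per unit cost.

\begin{proof}
We show that $\rate(T)\ge1/(\lambda p)$. This suffices. Indeed, the paid path has rate $1/p\ge1/(\lambda p)$, and a successful search of $N_1$ crosses one of its $K+1$ parallel parts. Summing Lemma~\ref{lem:copy} over the parts then gives $\rate(N_1)\ge1/(\lambda p)\ge gA$.

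Fix a search of $T$. Let $C$ be its cost, and let $Z$ be the number of tickets whose starting vertex it reaches. No coin of a ticket is seen before its starting vertex is reached. So reaching that vertex is independent of whether the ticket wins, and $\p[\text{success}]\le p\cdot\E[Z]$. It remains to prove
\begin{equation}\label{eq:goal}
\E[Z-\lambda C]\le0.
\end{equation}

Condition on the private randomness of the search and on all ticket coins. The search is now a deterministic function of the coins of the random variables. None of these is seen before $v_0$ is reached, so the search reaches $v_0$ either always or never. In the second case $Z=0$ and we are done. Assume the first.

\smallskip
\noindent\textbf{Step 1: Finishing the trial.} Suppose that the search ends, by success or by giving up, without having reached $v_\nu$. For the analysis, prolong it as follows. For each unreached $v_i$ in increasing order, take the remaining arcs of the route to $\bar x_i$ and then the free arc to $v_i$. This increases $Z$ by $12M$ and $C$ by at most $6M$. As $\lambda\le2$, the quantity $Z-\lambda C$ does not decrease. So we may assume that every $v_i$ is reached.

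\smallskip
\noindent\textbf{Step 2: Reading off a strategy.} The random variables are already set by their coins. For $i\in I_\exists$, declare true the literal from which $v_i$ was entered. Every path from $s$ to $v_{i'}$ with $i'>i$ passes through $v_i$. Hence, when the arc into $v_i$ is chosen, no coin of a later variable has been seen. We have therefore defined a valid strategy for $\Phi$, and the number $W$ of clauses it satisfies has $\E[W]\le(1-\gamma)M$.

\smallskip
\noindent\textbf{Step 3: Accounting.} Let $X$ be the set of indices $i$ whose \emph{false} literal is reached, and let $D=\sum_{i\in X}d_i$. Every reached clause is either satisfied or contains one of these false literals. Thus
\[
Z~\le~12M+W+D.
\]

Next we list the routes that have been paid for in full. For $i\in I_\exists$, this includes the route to the true literal. For $i\in I_R$ with $x_i$ false, it also includes the route to the true literal $\bar x_i$, as there is no other way to $v_i$. Finally, it includes a route to the false literal for each $i\in X$, since a coin arc is present only when its head is true. All these routes are distinct, so
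\[
C~\ge~f+\sum_{i\in I_\exists}d_i+\sum_{i\in I_R:\ x_i\text{ false}}d_i+D.
\]
By~\eqref{eq:fee}, $\E[C]\ge12M+\E[D]$. Combining the two estimates,
\[
\E[Z-\lambda C]~\le~(13-\gamma)M-12\lambda M-(\lambda-1)\,\E[D]~\le~0.
\]
This proves~\eqref{eq:goal}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:concise}}

Define $N_h=N_1\circ N_{h-1}$ for $h\ge2$. Each $N_h$ contains an $s$--$t$ path of $p^{-h}$ paid arcs, so $\dfs(N_h)$ is finite. Lemmas~\ref{lem:product}, \ref{lem:yes} and~\ref{lem:no} give
\begin{equation}\label{eq:power}
\val(\Phi)=1~\Longrightarrow~\dfs(N_h)\le A^h,\qquad\quad
\val(\Phi)\le1-\gamma~\Longrightarrow~\rate(N_h)\ge g^hA^h.
\end{equation}

\begin{lemma}[Key Lemma]\label{lem:key}
Given $\Phi$ and $h\ge1$, one can construct in time $|\Phi|^{O(h)}$ a simple instance of \CTP on $n$ vertices, and a number $B\in[4,4n]$, such that:
\begin{itemize}[itemsep=0pt,topsep=2pt]
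\item if $\val(\Phi)=1$, then $\OPT\le B$;
\item if $\val(\Phi)\le1-\gamma$, then every partial policy has $\E[\text{length}]\ge\frac14g^hB\cdot\p[\text{$t$ is reached}]$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the instance $G(N_h)$ and $B=4LA^h$. The number $S=|N_h|$ satisfies $p^{-h}\le S\le|N_1|^h$. In particular $S\ge1300$, and $S\ge(gA)^h$ by~\eqref{eq:params}. The escape path gives $n\ge LS\ge B/4$. The two claims now follow from~\eqref{eq:power} and Lemma~\ref{lem:valve}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha=\alpha(n)$ be the factor in question, and suppose that $h$ is chosen so that
\begin{equation}\label{eq:h}
g^h\ge36\,\alpha(n).
\end{equation}
In the two cases of Lemma~\ref{lem:key} we have $\OPT\le B$ and $\OPT\ge9\alpha B$, respectively. So an $\alpha$-approximation of \OPT distinguishes them.

An $\alpha$-approximate policy distinguishes them by the following \emph{test}. Sample the edges, run the policy for at most $3\alpha B$ steps, and accept if it reaches $t$. In the first case, the test accepts with probability at least $2/3$ by Markov's inequality. In the second case, the truncated policy is a partial policy of length at most $3\alpha B$. So the test accepts with probability at most $12\alpha/g^h\le1/3$. The test simulates $n^{O(1)}$ moves.

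It remains to choose $h$. By Lemma~\ref{lem:key}, $\log n\le c_1h\log|\Phi|$ for a constant $c_1$. We may assume that the input is sufficiently large.

\smallskip
\noindent\textbf{Part (a).} A constant $h$ satisfies~\eqref{eq:h}. The reduction then takes polynomial time, and Theorem~\ref{thm:cfls} applies.

\smallskip
\noindent\textbf{Part (b).} Take $h=\lceil(\log|\Phi|)^{1/\epsilon}\rceil$, so that the reduction takes quasi-polynomial time. Then $\log n\le c_1h^{1+\epsilon}$. Hence $\log\alpha(n)=O(h^{1-\epsilon^2})=o(h)$, which gives~\eqref{eq:h}.

\smallskip
\noindent\textbf{Part (c).} Since 3-SAT is in \PSPACE, Theorem~\ref{thm:cfls} maps a 3-SAT instance on $m$ variables to a formula $\Phi$ of size $m^{O(1)}$. Take $h=\lceil\sqrt m\,\rceil$. Then $\log n=O(\sqrt m\log m)$, and so $\log n/\log\log n\le c_2h$ for a constant $c_2$. For $\alpha(n)=n^{c/\log\log n}$ we get $\log\alpha(n)\le c\,c_2h$, which gives~\eqref{eq:h} whenever $c<(\log g)/c_2$. A polynomial-time approximation would thus decide 3-SAT in time $2^{O(\sqrt m\log m)}$.
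\end{proof}

\thmConcise*

\begin{proof}
Choose a constant $h$ satisfying~\eqref{eq:h}. On input $\Phi$, Merlin sends a circuit for the instance of Lemma~\ref{lem:key}. Arthur runs the test above, and rejects if the circuit makes an illegal move. If $\val(\Phi)=1$, some polynomial-size circuit is accepted with probability at least $2/3$. If $\val(\Phi)\le1-\gamma$, every circuit defines a partial policy and is accepted with probability at most $1/3$. By Theorem~\ref{thm:cfls}, $\PSPACE\subseteq\mathsf{MA}$.
\end{proof}

\section{Directed \CTP}\label{sec:directed}

\thmDirected*

\noindent\textbf{Intuition.} In a directed graph a mistake can be made permanent. We turn each paid arc into a small risk of being expelled from the network. This converts the gap in cost into a gap in failure probability, which repetition amplifies exponentially.

\subsection{The Construction}

Fix a constant $h$ with $g^h\ge8$. Let $N=N_h$, $S=|N|$, $\delta=1/(4A^h)$ and $b=(4S)^{\lceil1/\epsilon\rceil}$.

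Take $b$ copies of $N$, called \emph{stages}, with sources $s_1,\dots,s_b$ and a common sink $t$. Add a vertex $s_{b+1}$ and an arc $(s_{b+1},t)$ of length $1$. Every other arc will have length $0$ when present. The traveler starts at $s_1$. In stage $i$, keep the free and coin arcs, and make two changes.
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item Give each vertex of the copy of $N$, other than $s_i$ and $t$, an always-present arc back to $s_i$.
\item Replace each paid arc $e=(u,v)$ by a new vertex $w_e$ and three arcs. The arcs $(u,w_e)$ and $(w_e,s_{i+1})$ are always present. The \emph{risky} arc $(w_e,v)$ is missing with probability $\delta$, independently of all others.
\end{itemize}
The vertices $w_e$ have no arc back to $s_i$. So a traveler who finds a risky arc missing must leave the stage, and cannot return to it.

\subsection{Proof of Theorem~\ref{thm:directed}}

The expected length of a policy is the probability that it uses the arc $(s_{b+1},t)$.

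\smallskip
\noindent\textbf{Case (1): $\val(\Phi)=1$.} In each stage, imitate an optimal depth-first search of $N$. To get to the tail of the next arc, return to $s_i$ and follow the tree path. If a risky arc is missing, move to the next stage. By a union bound and~\eqref{eq:power}, this happens with probability at most $\delta\cdot\dfs(N)\le1/4$. The stages are independent, so $\OPT\le4^{-b}$.

\smallskip
\noindent\textbf{Case (2): $\val(\Phi)\le1-\gamma$.} Fix a policy, and condition on any history with which it enters stage $i$. No arc of the stage has been seen before. Define a search of $N$ that samples the risky arcs privately and simulates the traveler until she leaves the stage. Whenever she visits a vertex of $N$ for the first time, the search takes the corresponding arc of $N$. The search succeeds exactly when she reaches $t$ from this stage.

Its cost is at most the number of distinct vertices $w_e$ that she visits. Each new one expels her with probability $\delta$, so the expected cost is at most $1/\delta=4A^h$. By~\eqref{eq:power}, $\rate(N)\ge8A^h$. Hence she reaches $t$ from this stage with probability at most $1/2$. She must reach $t$ eventually, so otherwise she moves on to $s_{i+1}$. It follows that $\OPT\ge2^{-b}$.

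\smallskip
The two cases differ by a factor of $2^b$. The construction takes polynomial time and has $n\le4Sb\le b^{1+\epsilon}$ vertices. Thus $n^{1-\epsilon}<b$, and Theorem~\ref{thm:cfls} completes the proof. \qed

\appendix

\section{Proof of Corollary~\ref{cor:edge}}\label{app:cor}

\corEdge*

\begin{proof}
Start from the instance of Lemma~\ref{lem:key}, and put $\Lambda=g^hB/4$.

For \SEdge, make $s$ the root, attach $n$ new leaves to $t$ by edges of length $0$, and set $k=n+1$. Visiting $k$ vertices requires reaching $t$, and costs nothing more once $t$ is reached. So the optimum is unchanged. Requiring a return to the root changes it by a factor of at most $2$.

For identically distributed lengths, replace each sure edge by a bundle of $r=\lceil\log(n^3\Lambda)\rceil$ parallel edges. Give every edge length $1$ or $\Lambda$, each with probability $1/2$. On a former coin edge, length $\Lambda$ stands for ``missing''.

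Suppose $\val(\Phi)=1$. Follow the original policy along edges of length $1$. With probability at most $n^22^{-r}$ some needed bundle has no such edge, and then we finish along any path, at cost at most $n\Lambda$. Hence $\OPT\le B+1\le2B$.

Suppose $\val(\Phi)\le1-\gamma$, and consider a policy that uses an edge of length $\Lambda$ with probability $\pi$. Stop it just before the first such edge. With the bundles sampled privately, this is a partial policy for the original instance that reaches $t$ with probability $1-\pi$. By Lemma~\ref{lem:key}, the full policy has expected length at least $\Lambda(1-\pi)+\Lambda\pi=\Lambda$.

Both reductions have at most $2n$ vertices and a gap of at least $g^h/8$. The choices of $h$ in the proof of Theorem~\ref{thm:main} now apply, with a smaller $c$ if necessary.
\end{proof}

\end{document}
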